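# Vanishing roughness can destroy the inviscid limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth three-dimensional channels that converge to a flat channel as the viscosity vanishes, and bounded initial data that equal a uniform stream outside layers of vanishing thickness. The solutions of the unforced Navier–Stokes equations do not converge to that stream, even weakly. Their energy dissipation and drag stay bounded below. This holds for every Leray–Hopf solution, with the no-slip condition or any Navier slip condition.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\Omega_0=\{(x,y,z)\in\mathbb T\times\mathbb R\times\mathbb T:0<y<1\}$. The uniform stream $e=(0,0,1)$ is a steady Euler flow in $\Omega_0$. In a domain $\Omega$ close to $\Omega_0$ we consider
$$
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0,
$$
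$$
u\cdot n=0,\qquad (2\,\mathsf Du\,n+\lambda u)_{\tan}=0\quad\text{on }\partial\Omega. \tag{1}
$$
Here $\mathsf Du$ is the symmetric gradient, $n$ is the outer normal and $\lambda\in[0,\infty]$. The value $\lambda=\infty$ means no slip. The question is whether $u\to e$ when the viscosity and the roughness vanish together and $u(0)\to e$ in $L^2$.

### Known results

- **Rough walls.** Gérard-Varet, Lacave, Nguyen and Rousset [10] proved convergence to Euler in two dimensions with Navier slip. Their walls are $y=\varepsilon^{1+\alpha}\eta(x/\varepsilon)$, with $\varepsilon^{N}\lesssim\nu\lesssim\varepsilon^7$. In a fixed smooth domain with $\lambda<\infty$, convergence holds while the Euler flow is smooth [14].
- **Flat no-slip walls.** Kato [15] showed that convergence is equivalent to vanishing dissipation. Whether it always holds is open; see [8, 18]. Prandtl layers can be unstable in $L^\infty$ [11], which does not contradict $L^2$ convergence. Vasseur and Yang [18] proved $\limsup\|u(t)-e\|_{L^2}^2\le Ct$. Convex-integration solutions of Euler attain this order [18], but they are not known to be limits of Leray–Hopf solutions.
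- **Obstacles.** Sparse small obstacles leave the Euler limit unchanged [16]. Obstacles spread through a fixed volume can produce a friction term [13].
- **Anomalous dissipation.** Examples such as [3, 6] use viscosity-dependent body forces.

### The new result

**Theorem 1.** *There are absolute constants $c_0,C_0>0$ with the following property. For each $h\in(0,\frac14)$ and every sufficiently small $\nu>0$, there exist a smooth domain $\Omega$ diffeomorphic to $\Omega_0$ and a divergence-free $u_0\in C_c^\infty(\Omega)$ such that:*

**(a)** *$\{h<y<1\}\subset\Omega\subset\{-h<y<1+h\}$, and $\partial\Omega$ has area at most $2+h$;*

**(b)** *$|u_0|\le C_0$, and $u_0=e$ for $h\le y\le1-h$;*

**(c)** *for every $\lambda\in[0,\infty]$, every Leray–Hopf solution of (1) with datum $u_0$ satisfies, for $h\le t\le1$,*
$$
2\nu\int_0^t\|\mathsf Du\|_{L^2}^2\ge c_0t,\qquad
\|u(t)-e\|_{L^2}^2\ge c_0t,\qquad
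\int_\Omega u(t)\cdot e\le1-c_0t+C_0h .
$$

Let $h=h(\nu)\to0$ slowly. Then the domains converge to $\Omega_0$ and the data converge to $e$ in every $L^p$, $p<\infty$. The three inequalities give anomalous dissipation, separation at the rate appearing in [18], and a nonvanishing drag.

To my knowledge, this is the first counterexample to the joint limit of vanishing viscosity and roughness. It also appears to be the first example of anomalous dissipation without forcing in which the limiting domain and datum have a global smooth Euler solution and no obstacles remain in the bulk.

For $\lambda<\infty$ the roughness is provably the cause. In $\Omega_0$ itself, the energy inequality gives $\|u(t)-e\|_{L^2}^2\le\|u(0)-e\|_{L^2}^2+\nu\lambda t$.

The theorem does not settle the flat no-slip problem or the two-dimensional problem. Our wall depends on $\nu$ and is not a graph: it is a canopy of tiny ellipsoids on thin stalks. The datum is specially prepared near the wall.

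### Method

A layer of thickness $h$ holds energy $O(h)$, so friction there matters only if bulk fluid is continually brought to the wall. Our wall does this passively. It converts part of the streamwise energy into thin jets, which invade the channel behind an exact travelling front of the two-dimensional Euler equations. The return flow between the jets supplies fresh energy. The main difficulty is to control this feedback loop for an unbounded number of turnover times.

We use $z$-independent flows as in [3], Brinkman homogenization [1, 9, 13], and the rugosity effect [4, 5]. The front is found by the variational method for heteroclinics, as in [7]. Stability rests on a variant of Arnold's energy–Casimir functional [2], with a vorticity weight vanishing at the wall as in [10].

**Notation.** $\|\cdot\|$ is the $L^2$ norm. The function $\Xi$ is smooth and nondecreasing, with $\Xi=0$ on $(-\infty,\frac12]$ and $\Xi=1$ on $[1,\infty)$.

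## 2. Realizing a friction law by a wall

The Stokes resistance matrix of an ellipsoid with semi-axes $a_i$ has eigenvalues [12, Ch. 5]
$$
R_i=16\pi\Big(\int_0^\infty\Big(1+\frac{a_i^2}{a_i^2+s}\Big)\prod_j(a_j^2+s)^{-1/2}ds\Big)^{-1}.
$$
At the unit sphere, $R_i=6\pi$ and $\partial R_i/\partial a_j=6\pi(2-\delta_{ij})/5$. This Jacobian is invertible. Using rotations and dilations, we find $\epsilon_0\in(0,\frac12)$ such that every symmetric $K$ with $|K-\sigma I|\le\epsilon_0\sigma$, $\sigma>0$, is the resistance matrix of a nearly spherical ellipsoid of diameter $O(\sigma)$. Call these matrices, and $0$, *admissible*. They form a convex cone.

**Proposition 2.** *Fix $\nu,\delta>0$. Let $K$ be a smooth admissible matrix field with compact support in $\{0<y<h\}$. Let $U_0\in C_c^\infty(\Omega_0)$ be divergence free and equal to $e$ near $\{h\le y\le1-h\}$. Assume both are independent of $z$. Let $U$ be the $z$-independent solution of*
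$$
\partial_tU+U\cdot\nabla U+\nabla p=\nu\Delta U-KU,\quad \operatorname{div}U=0,\quad U|_{\partial\Omega_0}=0,\quad U(0)=U_0, \tag{2}
$$
*and put $\mathcal D(t)=\nu\|\nabla U\|^2+\int U\cdot KU$.*

*Then there are $\Omega$ and $u_0$ as in (a) and (b), with the bound $|u_0|\le C\|U_0\|_\infty$ for an absolute $C$, such that every Leray–Hopf solution of (1), for every $\lambda$, satisfies*
$$
\|u(t)-U(t)\|+\Big|\int_0^t\big(2\nu\|\mathsf Du\|^2-\mathcal D\big)\Big|\le\delta\qquad(0\le t\le1).
$$
*Fields are extended by zero outside their domains.*

*Proof.* System (2) is the two-dimensional Navier–Stokes system coupled to a drift–diffusion equation by bounded linear terms. The usual two-dimensional theory gives a global solution $U\in C_tH^2\cap L^2_tH^3$ with $\partial_tU\in L^2_tH^1$. After mollifying in time we may assume that $U$ and $\partial_tU$ are Lipschitz in space. This leaves an arbitrarily small $L^2_{t,x}$ error in (2).

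For a divergence-free $V$ vanishing on the boundary, put
$$
\mathcal L_V(\varphi)=\int\partial_tV\cdot\varphi-V\otimes V:\nabla\varphi+2\nu\,\mathsf DV:\mathsf D\varphi .
$$
Let $r(t)$ be its supremum over divergence-free test fields with $\|\varphi\|+\|\mathsf D\varphi\|\le1$. We build $V$ with $\|V\|_\infty\le C\|U\|_\infty$ for which
$$
\sup_t\|V-U\|,\qquad \big\|\nu\|\nabla V\|^2-\mathcal D\big\|_{L^1_t},\qquad \|r\|_{L^2_t} \tag{3}
$$
are arbitrarily small. Test fields vanish on the boundary in Steps 1 and 2. In Step 3 they are only tangent to it.

*Step 1: ellipsoids.* Divide $\Omega_0$ into cubes of side $\varepsilon$ with centres $\mathbf x_i$. At $\mathbf x_i$ place an ellipsoid with resistance matrix $\varepsilon^3K(\mathbf x_i)/\nu$.

The decaying Stokes flow equal to a vector $\eta$ on this ellipsoid has $j$-th derivatives $O(\varepsilon^3|\mathbf x-\mathbf x_i|^{-1-j})$. Truncate its vector potential and its pressure in the shell $\varepsilon/4<|\mathbf x-\mathbf x_i|<\varepsilon/2$. This gives a divergence-free field $P_i\eta$, supported in the cube and equal to $\eta$ on the ellipsoid. Outside the ellipsoid,
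$$
-\Delta(P_i\eta)+\nabla\pi=-F_i\eta,\qquad F_i=O(1).
$$
Momentum balance gives $\nu\int F_i=\varepsilon^3K(\mathbf x_i)$. Set
$$
V=U-\sum_iP_iU(t,\mathbf x_i)-\sum_i\operatorname{curl}(\rho_i\mathcal A_i).
$$
Here $\mathcal A_i$ is the Poincaré-lemma potential of $U-U(t,\mathbf x_i)$ centred at $\mathbf x_i$, and $\rho_i$ is a cutoff at scale $\varepsilon^3$ equal to $1$ on the ellipsoid.

The field $V$ vanishes on the ellipsoids. The last sum has bounded gradient and support of volume $O(\varepsilon^6)$. Also $\|V-U\|+\|\partial_t(V-U)\|=O(\varepsilon^2)$. Poincaré's inequality on each cube gives
$$
\nu\int\nabla V:\nabla\varphi=\nu\int\nabla U:\nabla\varphi+\int KU\cdot\varphi+O(\varepsilon)\|\varphi\|_{H^1}.
$$
This makes $r$ small. Taking $\varphi=V$ shows that $V$ is bounded in $H^1$, and then that $\nu\|\nabla V\|^2\to\mathcal D$. Fix $\varepsilon$ small.

*Step 2: stalks.* Join the ellipsoids to $\{y=0\}$ by disjoint smooth arcs in $\{y<h\}$, transversal at their ends. Near an arc choose coordinates $(\xi,s)\in\mathbb R^2\times\mathbb R$ in which the arc is $\{0\}\times[0,1]$ and the solid is $\{s\le0\}\cup\{s\ge1\}$.

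View $V$ as a closed Lipschitz 2-form. The radial homotopy in $\xi$ gives $V=d\mathcal A$, where $\mathcal A=O(|\xi|)$, $\nabla\mathcal A=O(1)$, and $\mathcal A=0$ in the solid. Replace $V$ by $d(\rho\mathcal A)$ with $\rho=1-\Xi(\log|\xi|/\log\varepsilon')$.

For $j=1,2$ we have $|\nabla^j\rho|\le C|\xi|^{-j}/|\log\varepsilon'|$. Hence, as $\varepsilon'\to0$, the changes in $V$ and $\partial_tV$ tend to zero in $H^1$, and $\|V\|_\infty$ increases by $o(1)$. The new $V$ vanishes near the arcs. Thicken the arcs slightly and smooth the junctions. We obtain a domain $\Omega'$ diffeomorphic to $\Omega_0$, with boundary area as close to $2$ as we wish.

*Step 3: wrinkles.* On each boundary torus of $\Omega'$ take angular coordinates $s_1,s_2$. Push the boundary outward by $\varepsilon''k^{-1}(3+\sin ks_1+\sin ks_2)$, where $\varepsilon''>0$ is fixed and small enough for (a). The resulting domains $\Omega_k$ are uniformly Lipschitz, so Korn's inequality holds uniformly in $k$ [17, 4].

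Let $\varphi_k$ be tangent to $\partial\Omega_k$, with $\|\varphi_k\|+\|\mathsf D\varphi_k\|\le1$. Along a subsequence, $\varphi_k\rightharpoonup\varphi$ in $H^1(\Omega')$. The traces on $\partial\Omega_k$, pulled back to $\partial\Omega'$, converge strongly in $L^2$ to the trace of $\varphi$. A normal to $\partial\Omega_k$ is $n-\varepsilon''\sum_j\cos(ks_j)\nabla s_j+o(1)$. Squaring the tangency condition and integrating gives, in the limit,
$$
\int_{\partial\Omega'}(\varphi\cdot n)^2+\tfrac12(\varepsilon'')^2\sum_j(\varphi\cdot\nabla s_j)^2=0 .
$$
Thus $\varphi\in H_0^1(\Omega')$. The suprema $r_k(t)$ over tangent fields therefore satisfy $\limsup_k r_k(t)\le r(t)$. They are uniformly bounded, so (3) is small for $\Omega=\Omega_k$ with $k$ large.

*Step 4: comparison.* Define $u_0$ by applying Steps 1 and 2 to $U_0$ and mollifying slightly. This is possible because $\overline{\Omega'}\subset\Omega$. For $f=u-V$, the relative energy inequality reads
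$$
\tfrac12\|f(t)\|^2+2\nu\int_0^t\|\mathsf Df\|^2\le\tfrac12\|f(0)\|^2+\int_0^t\Big(2\int(\mathsf Df\,f)\cdot V-\mathcal L_V(f)\Big).
$$
The boundary friction has the favourable sign, since $V=0$ on $\partial\Omega$. Gronwall's lemma applies with a constant depending only on $\nu$ and $\|U\|_\infty$. Making (3) and $\|f(0)\|$ small finishes the proof. ∎

## 3. A travelling front

It remains to find a suitable solution of (2). We work in magnified variables, with viscosity $\kappa$. Write the velocity as $(v,w)$, where $v=\nabla^\perp\psi=(-\psi_y,\psi_x)$. Put
$$
\omega=-\Delta\psi,\qquad K=\begin{pmatrix}K_\perp&b\\ b^{T}&\sigma\end{pmatrix}.
$$
Then (2) becomes
$$
(\partial_t+v\cdot\nabla-\kappa\Delta)\omega=\operatorname{curl}(K_\perp v+bw), \tag{4}
$$
$$
(\partial_t+v\cdot\nabla-\kappa\Delta)w=-b\cdot v-\sigma w. \tag{5}
$$
We take $\psi$ odd and $w$ even about $x=0$ and $x=1$, with the corresponding symmetry of $K$. All the objects below extend smoothly under these reflections.

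Let $\Sigma=(0,1)\times\mathbb R$, and let $\mathsf G$ be the inverse of $-\Delta$ on $\Sigma$ with Dirichlet conditions. Define
$$
g(s)=\Xi(s/\theta^2)\,\big[1+\theta\,(1-\Xi(s/\ell))\big].
$$
Here $\ell\le1/300$ is an absolute constant fixed in Section 4, and $0<\theta\ll\ell$. From now on $C$, $O(\cdot)$ and $\lesssim$ involve absolute constants, while $C_\theta$ and $c_\theta>0$ may depend on $\theta$. Bounds on derivatives are meant up to a fixed large order. Note that $g'\ge-C\theta$.

Let $p^0_\alpha\in H^1_0(0,1)$ solve $-p''=\mathbf 1_{(0,\alpha)}$. Explicitly,
$$
p_\alpha^0=(\alpha-\tfrac12\alpha^2)x-\tfrac12x^2\quad(x\le\alpha),\qquad p^0_\alpha=\tfrac12\alpha^2(1-x)\quad(x\ge\alpha).
$$
For $f\in H_0^1(0,1)$ we have $f(x)^2\le x(1-x)\int f'^2$. Hence, for any bounded function $\gamma$,
$$
\int_0^1\gamma f^2\le\Big(\int_0^1x(1-x)\gamma_+\Big)\int_0^1f'^2. \tag{6}
$$

**Lemma 3.** *There are $c=\frac19+O(\theta)$ and a smooth $\psi^F$ on $\Sigma$, vanishing on $\partial\Sigma$, such that $\Psi=\psi^F-cx$ satisfies*
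$$
-\Delta\Psi=g(\Psi),\qquad \partial_y\Psi<0,\qquad |\nabla\Psi|\le C .
$$
*Moreover $\psi^F\to0$ as $y\to+\infty$ and $\psi^F\to\bar p(x)$ as $y\to-\infty$, with derivatives, at the rate $C_\theta e^{-|y|}$. We have $\{\bar p>cx\}=(0,a)$ with $a=\frac23+O(\theta)$, and $\|\bar p-p^0_{2/3}\|_{C^1}=O(\theta)$.*

In particular, $\psi^F(x,y-ct)$ is the stream function of an exact Euler flow.

*Proof.* **The end states.** On $H^1_0(0,1)$ put
$$
J_c(p)=\int_0^1\Big(\tfrac12p'^2-\int_0^{p-cx}g\Big)dx .
$$
Suppose $c\ge\frac1{10}$ and $p\ne0$ is a critical point. Then $P=p-cx$ is concave, positive exactly on an interval $(0,a)$, and affine on $[a,1]$. It is symmetric about $a/2$ on $[0,a]$, so $P'(0)=-P'(a)=c/(1-a)\ge c$.

Since $|P''|\le2$, we get $c\le a<1$, and the set $\{0<P<\theta^2\}$ has measure $O(\theta^2)$. Thus $p=p_a^0+O(\theta)$ in $C^1$. Using $p(a)=ca$, we obtain
$$
c=\tfrac12a(1-a)+O(\theta),
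$$
$$
J_c(p)=\tfrac12ca^2-\tfrac16a^3+\tfrac18a^4+O(\theta)=\tfrac1{24}a^3(2-3a)+O(\theta).
$$

The functional $J_c$ increases with $c$, and $J_{1/10}(p^0_{2/3})<0$. Let $c\in(\frac1{10},1]$ be the supremum of the $c'$ with $\min J_{c'}<0$. Then $\min J_c=0$. Minimizers for $c'\uparrow c$ subconverge in $C^1$ to a minimizer $p$ of $J_c$, which is nonzero because $p'(0)\ge2c$.

By the formulas above, every nonzero minimizer has $a=\frac23+O(\theta)$ and integral $\frac5{81}+O(\theta)$. Also $c=\frac19+O(\theta)$.

**The connection.** Minimize
$$
I(\psi)=\int_{\mathbb R}\big(\tfrac12\|\psi_y\|^2_{L^2_x}+J_c(\psi(\cdot,y))\big)dy
$$
among functions equal to $p$ for $y\le-n$ and to $0$ for $y\ge n$. We use the identity $I(\max(f_1,f_2))+I(\min(f_1,f_2))=I(f_1)+I(f_2)$.

First, it lets us choose a minimizer with $0\le\psi_n\le p$. Second, for $s>0$ it shows that $\max(\psi_n,\psi_n(\cdot,\cdot+s))$ is again a minimizer. This function equals $\psi_n$ near $y=n$, hence everywhere by the strong maximum principle. So $\psi_n$ is nonincreasing in $y$.

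Translate so that $\int\psi_n(x,0)\,dx=\frac1{100}$, and take a weak $H^1_{\rm loc}$ limit $\psi^F$. The minimum values decrease to a limit. Therefore $I(\psi_n+f)-I(\psi_n)\ge-o(1)$ for each $f\in C_c^\infty(\Sigma)$. It follows that $\psi^F$ is a local minimizer with $I(\psi^F)<\infty$, and it solves the equation.

Its limits at $\pm\infty$ are zeros of $J_c$. By the normalization they are $0$ and a nonzero minimizer $\bar p$. Strict monotonicity follows from the maximum principle, and the gradient bound from $0\le g\le2$.

**The rate.** The function $g'(\bar p-cx)_+$ consists of two bumps of mass $3+O(\theta)$, located within $O(\theta^2)$ of $0$ and $a$. So the constant in (6) is $\frac23+O(\theta)$.

For $y\ll0$, the function $n(y)=\|\bar p-\psi^F(\cdot,y)\|_{L^2_x}$ therefore satisfies $n''\ge\frac{\pi^2}4n\ge n$. It tends to zero, so $n\le C_\theta e^{y}$. For $y\gg0$, $\psi^F$ is harmonic. Elliptic estimates give the stated decay. ∎

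## 4. A passive pump

We now connect the shear flow $\bar p$ to rest by a steady flow that is driven only through admissible friction.

Put $s_0=\bar p(a)=ca=\frac2{27}+O(\theta)$. Descending fluid with $\psi<s_0$ comes from ahead of the front, so its value of $w$ is known. The remaining descending fluid is recirculated, and we will not control $w$ there. The coupling $b$ must therefore vanish on those streamlines. The small overshoot in $g$ makes this possible.

### 4.1 Profiles

Let $\bar\omega=-\bar p''$. Let $x_1<x_2$ be the points where $\bar p-cx=\ell$. Then $x_1\le4\ell$, $a-x_2\le4\ell$, and $\bar\omega=1$ on $[x_1,x_2]$. For $\frac25\le\alpha\le\frac45$ define
$$
\omega_\alpha=\bar\omega\ \text{ on }[0,\tfrac13],\qquad \omega_\alpha=1-\Xi\big((x-\alpha)/\theta^2\big)\ \text{ on }[\tfrac13,1].
$$
Let $p_\alpha\in H_0^1$ solve $-p_\alpha''=\omega_\alpha$. Then $p_\alpha=p^0_\alpha+O(\theta)$ in $C^1$.

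**Lemma 4.** *There are $\mu$ comparable to $\theta$ and $\alpha_0\in[a+\frac\mu2,a+2\mu]$ such that, with $d=\bar p-p_{\alpha_0}$:*

1. *$d=0$ on $[0,x_2]$. On $[x_2,a+\frac\mu3]$ we have $d\le0$, $d'\le0$ and $|d|\le10\ell|d'|$.*
2. *$p_{\alpha_0}(a+\frac\mu3)\le s_0-\frac\mu{20}$.*
3. *For $\frac25\le\alpha\le\alpha_0$, the bound $p_\alpha\le s_0-\frac{\mu}{25}$ holds outside $(x_1,\alpha)$. It holds everywhere if $\alpha\le\frac12$.*

*Proof.* Let $a'=a-O(\theta^2)$ be the point near $a$ where $\bar p-cx=\theta^2$. Put $\mu=\int_{x_2}^{a'}(\bar\omega-1)$, which is comparable to $\theta$.

Choose $\alpha_0$ so that $\int(1-x)(\omega_{\alpha_0}-\bar\omega)=0$. This condition reads
$$
\int_a^{\alpha_0}(1-x)\,dx=\int_{x_2}^{a'}(1-x)(\bar\omega-1)\,dx+O(\theta^2),
$$
which gives the stated range of $\alpha_0$. It also says that $d'(0)=0$, so $d=0$ on $[0,x_2]$.

On $[x_2,a']$ we have $d''\le0$, hence $|d|\le4\ell|d'|$, and $d'(a')=-\mu$. On $[a',a+\frac\mu3]$ we have $|d''|\le1$, hence $|d'+\mu|\le\frac\mu2$ and $|d|\le5\ell\mu$. This proves part 1.

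Since $\bar p'\le-\frac15$ on $[a,1]$, we get $p_{\alpha_0}(a+\frac\mu3)\le s_0-\frac\mu{15}+5\ell\mu$. This proves part 2.

For $x\ge\alpha$,
$$
p_\alpha(x)\le p_\alpha(\alpha)=f(\alpha)+O(\theta^2),\qquad f(\alpha)=(1-\alpha)\Big(\tfrac12\alpha^2+\int_0^{1/3}x(\bar\omega-1)\Big).
$$
Here $f''\le-\frac15$ and $f'(\alpha_0)=O(\theta)$. So $f(\alpha)\le f(\alpha_0)+O(\theta^2)$, and part 2 gives the bound. For $x\le x_1$ we have $p_\alpha\le2\ell$. Finally, $\max p^0_{1/2}=\frac9{128}<\frac2{27}$. ∎

Put $s_j=s_0-j\mu/200$. For $1\le j\le5$, let $\chi_j$ be a smooth cutoff equal to $1$ near $(-\infty,s_{j+1}]$ and to $0$ near $[s_j,\infty)$.

For a large parameter $H$ define
$$
\tau(y)=\frac1H\int_0^H\frac{ds}{1+e^{s-y}}.
$$
This function increases from $0$ to $1$, and
$$
\tau'\le\min(\tau,H^{-1},C_He^{-|y|}),\qquad |\tau''|\le\tau',\qquad |\tau^{(k)}|\le C_k\tau' .
$$

### 4.2 Two stages

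**Proposition 5.** *There is an absolute $W\ge1$ such that, for $H$ large depending on $\theta$, there are smooth triples $(\psi^A,\Phi^A,K^A)$ and $(\psi^B,\Phi^B,K^B)$ on $\Sigma$ with the following properties.*

1. *The limits in $y$ match: $\psi^B(-\infty)=0$, $(\psi^B,\Phi^B)(+\infty)=(\psi^A,\Phi^A)(-\infty)$, and $\psi^A(+\infty)=\bar p$. Also $\Phi^A(x,+\infty)=0$ for $x\ge\frac13$.*
2. *$|\Phi|+|\nabla\psi|\le C$, and the derivatives of $\psi$ and $\Phi$ are bounded by $C_\theta$. The functions $\psi_y,\Phi_y,K$ and their derivatives are bounded by $C_\theta\tau'$.*
3. *$K$ is admissible, and $b$ is supported in $\operatorname{supp}\chi_4(\psi)$.*
4. *With $w=We^{-\Phi}$ and $\kappa=0$, equation (4) holds everywhere, and (5) holds where $\chi_1(\psi)=1$.*
5. *$K^B\gtrsim\tau\tau'I$ for $x\le\frac1{10}$.*

*Proof.* In each stage we choose $\psi$ and a force $F$ with $\operatorname{curl}F=-v\cdot\nabla\omega$. We then arrange that $K_\perp v+bw=-F$. Below, $\chi_j$ means $\chi_j(\psi)$.

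**Stage A.** Take $\psi^A=p_{\alpha_0}+\tau d$ and $F=v\cdot\nabla v$. Then $v_1=-\tau'd$ and
$$
F_1=\tau'^2dd'-\tau''v_2d,\qquad F_2=\tau'(v_2d'-d\,\partial_xv_2).
$$
Thus $|F|\lesssim\tau'$, and $F=0$ for $x\le x_2$. For $x\ge x_2$ we have $v_2\le-\frac15$ and $|\partial_xv_2|\le2$.

By Lemma 4, the set $\{\psi^A\ge s_6\}$ lies in $\{x<a+\frac\mu3\}$. On that region define
$$
\sigma_1=-\frac{F_2}{v_2},\qquad k=-\frac{F_1+\sigma_1v_1}{v_2},
$$
$$
K_1=(1-\chi_5)\begin{pmatrix}\sigma_1&k&0\\k&\sigma_1-kv_1/v_2&0\\0&0&\sigma_1\end{pmatrix},
$$
with all entries zero for $x\le x_2$. Extend $K_1$ by zero. Its upper block maps $v$ to $-(1-\chi_5)F$.

Lemma 4(1) gives $\sigma_1\ge\frac12\tau'|d'|$ and $|k|\le C\ell\sigma_1$, with $C$ independent of $\ell$. We fix $\ell$ so small that $K_1$ is admissible.

The set $\{\psi^A\le s_0\}$ has an ascending component in $\{x<\frac13\}$ and a descending component in $\{x\ge a\}$. On the descending component put
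$$
\Phi^A=\chi_1(1-\chi_5)\log\frac{\bar p'(1)}{v_2}+M\chi_4\,(1-\tau),\qquad S=M\chi_4\,\tau'|v_2|,
$$
where $M$ is a large absolute constant. On the ascending component let $S=0$, and let $\Phi^A$ be a function of $x$ alone, chosen below. Elsewhere let $\Phi^A=S=0$. Since $F_2=v\cdot\nabla v_2$, we have
$$
v\cdot\nabla\Phi=\chi_1(K_1)_{33}+S,\qquad S\ge\chi_5|F|. \tag{7}
$$

**Stage B.** Let $\alpha(\tau)=\frac25+(\alpha_0-\frac25)\tau$. Fix a smooth nondecreasing $A(\tau)$, equal to $\tau$ near $0$ and to $1$ for $\tau\ge\frac13$. Put
$$
\omega^B=A\,\omega_{\alpha},\qquad \psi^B=\mathsf G\omega^B,\qquad F=\Big(0,-\int_{1/3}^xv\cdot\nabla\omega^B\,dx'\Big),\qquad K_1=0 .
$$
The difference $\psi^B-Ap_\alpha=\mathsf G\,\partial_y^2(Ap_\alpha)$ is bounded, with its derivatives, by $C_\theta\tau'$.

For large $H$, Lemma 4(3) shows that $\psi^B\ge s_6$ forces $\tau>\frac13$ and $x_1<x<\alpha$. In that case $\nabla\omega^B=0$ along the segment of integration defining $F$. Hence $F=\chi_5F$.

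The Green function of $\Sigma$ is
$$
\sum_{n\ge1}(\pi n)^{-1}e^{-\pi n|y-y'|}\sin n\pi x\,\sin n\pi x' .
$$
It is positive and at most $-\pi^{-1}\log(1-e^{-\pi|y-y'|})$. It is $\gtrsim\sin\pi x\sin\pi x'$ when $1\le|y-y'|\le2$.

Now $\partial_y\omega^B\ge0$, and both $\int\partial_y\omega^B\,dx$ and $\int\sin(\pi x)\partial_y\omega^B\,dx$ are comparable to $\tau'$. Over a distance $s$, the functions $\tau$ and $\tau'$ change by a factor at most $e^{s}$. Therefore, with absolute constants,
$$
\tau'\sin\pi x\lesssim\psi^B_y\lesssim\tau',\qquad \tau\sin\pi x\lesssim\psi^B\lesssim\tau .
$$
Since $|\omega^B|\lesssim\tau$, the local $C^{1,1/2}$ norm of $\psi^B$ is $O(\tau)$. It follows that $|v|\lesssim\tau$, and that $\cos(\pi x)\psi^B_x\gtrsim\tau$ in fixed neighbourhoods of $x=0$ and $x=1$. Also $\int|\partial_x\omega^B|dx\lesssim\tau$, so $|F|\lesssim\tau\tau'$.

Put $\Lambda=(M_0+\tau)\cos\pi x$. For a large absolute $M_0$,
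$$
v\cdot\nabla\Lambda=\pi(M_0+\tau)\sin(\pi x)\,\psi^B_y+\tau'\cos(\pi x)\,\psi^B_x\gtrsim\tau\tau' .
$$
So (7) holds, for $M$ large, with
$$
\Phi^B=\Theta(\psi^B)+M\chi_4\Lambda,\qquad S=M\chi_4\,v\cdot\nabla\Lambda .
$$

Choose $\Theta$ so that $\Phi^B(x,+\infty)=\Phi^A(x,-\infty)$ on the descending branch of $p_{\alpha_0}$. Then $\Theta$ is bounded by an absolute constant and vanishes above $s_1$. It extends smoothly and evenly through $0$, because $p_{\alpha_0}$ is linear near $x=1$. On the ascending component of Stage A, set $\Phi^A=\Phi^B(x,+\infty)$.

**The friction.** In both stages let $w=We^{-\Phi}$ and
$$
\sigma_2=\frac{Sw^2+\chi_5F\cdot v}{w^2-|v|^2},\qquad b=-\frac{\chi_5F+\sigma_2v}{w},\qquad K=K_1+\begin{pmatrix}\sigma_2I&b\\b^T&\sigma_2\end{pmatrix}.
$$
Then $\sigma_2v+bw=-\chi_5F$ and $b\cdot v+\sigma_2w=Sw$. Together with (7), this gives property 4.

Since $|\Phi|+|v|\le C$, a large absolute $W$ gives $\sigma_2\ge S/2$ and $|b|\le\epsilon_0\sigma_2$. This gives properties 3 and 5. Properties 1 and 2 follow from the formulas. ∎

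## 5. An approximate solution

Let $L$ be large, let $\kappa=e^{-L/2}$, and let $20L/h\le Y\le40L/h$. We study (4)–(5) on $(0,1)\times(0,Y)$ for $0\le t\le Y$, with no slip at $y=0$ and $y=Y$.

The parameters are chosen in the order $h,\theta,H,L$. The symbol $o(1)$ denotes a quantity that, for fixed $h$ and $\theta$, is uniformly as small as we wish when $H$ is large and then $L$ is large.

From now on, $\psi^F$ and $\Psi$ are evaluated at $(x,y-15L-ct)$. Stage A is evaluated at $(x,y-8L)$ and Stage B at $(x,y-5L)$. Define:

| Range of $y$ | $\psi_*$ | $\Phi$ | $K$ |
|---|---|---|---|
| $y\le3L$ | $0$ | $\Phi^B(x,-\infty)$ | $0$ |
| $[4L,6L]$ | $\psi^B$ | $\Phi^B$ | $K^B$ |
| $[7L,9L]$ | $\psi^A$ | $\Phi^A$ | $K^A$ |
| $[10L,12L]$ | $\psi^F$ | $\Phi^A(x,+\infty)$ | $0$ |
| $[13L,16L+ct]$ | $\psi^F$ | $0$ | $0$ |
| $y\ge17L+ct$ | $0$ | $0$ | $0$ |

In the gaps, interpolate convexly using cutoffs in $y$. Apart from $\Phi$ on $[12L,13L]$, the interpolated quantities and their derivatives differ by at most $C_{\theta,H}e^{-L}=o(\kappa^{3/2})$. The matrix $K$ is admissible, independent of time, and $o(1)$ in $C^1$.

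Let $\chi(y)$ be a cutoff at scale $L$, equal to $1$ on $[L,Y-L]$ and vanishing near the walls. Put
$$
v_*=\nabla^\perp\psi_*,\quad \omega_*=-\Delta\psi_*,\quad w_*=\chi We^{-\Phi},\quad D=\partial_t+v_*\cdot\nabla .
$$
Note that $v_*$ is supported in $3L\le y\le Y-3L$.

Let $R_\omega$ and $R_w$ be the residuals of this flow in (4) and (5). Then $|R_\omega|\le C_\theta\kappa$ and $|R_w|\le C_\theta$ everywhere. Moreover $|R_w|+|\nabla R_w|\le C_\theta\kappa$ outside
$$
\mathcal B=\{y\le10L,\ \psi_*\ge s_2\}\cup\{12L\le y\le13L,\ x\le\tfrac13\}.
$$
The next lemma expresses that errors made in $\mathcal B$ are never carried to the support of $b$.

**Lemma 6.** *There are smooth weights $\zeta>0$ and $0\le\Gamma\le1$ such that:*

1. *$D\zeta\le o(1)\zeta$, $|\nabla\zeta|\le C_\theta L\zeta$ and $\zeta|R_w|\le C_\theta\kappa$.*
2. *$\zeta\le1$ on $\operatorname{supp}\nabla w_*$, and $\zeta=\Gamma=1$ on $\operatorname{supp}b$.*
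3. *$\operatorname{supp}\Gamma\subset\{2L\le y\le13L,\ \zeta\ge1\}\setminus\mathcal B$.*
4. *$|\nabla\Gamma|\le C_\theta$ and $D\Gamma\le C_\theta\kappa\zeta^2$.*

*Proof.* Put
$$
\varphi_-=1-\chi_2(\psi_*),\qquad \varphi_+=1-2\chi_1(s_0+\Psi).
$$
Let $\varphi=\varphi_-$ below $11L$ and $\varphi=\varphi_+$ above $12L$, with a monotone interpolation in between. Cut $\varphi$ off to zero in $[Y-3L,Y-2L]$. Set $\zeta=\kappa^{\varphi}$.

Where they are used, $D\varphi_\pm=O(\kappa^{3/2})$. In the interpolation zone the flow is $\bar p$, up to the same error. For that flow, $\bar p'\,(\varphi_+-\varphi_-)\ge0$. Indeed:

- Where $\bar p'>0$, we have $\Psi\ge0$, so $\varphi_+=1$.
- Where $\bar p'<0$ and $\varphi_-<1$, we have $x>a$ and $s_0+\Psi\le\bar p<s_2$, so $\varphi_+=-1$.

Hence $D\varphi\ge-C\kappa^{3/2}$, which gives $D\zeta\le o(1)\zeta$. Also $\varphi=1$ on $\mathcal B$. Where $\varphi<0$, we have $w_*=W$, $K=0$ and $R_w=0$. This proves the claims about $\zeta$.

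Let $\Gamma$ be $\chi_3(\psi_*)$ multiplied by monotone cutoffs in $y$, as follows:

- Switch it on in $[2L,3L]$, where $v_*=0$.
- On the ascending component, switch it off in $[10L,11L]$. This contributes a nonpositive term to $D\Gamma$.
- On the descending component, switch it off in $[12L,13L]$, where $\zeta=\kappa^{-1}$.

The claims about $\Gamma$ follow. ∎

**Lemma 7.** *There are smooth $\gamma(t,x,y)$ and $c_*(y)$ on $\Sigma$, bounded with their derivatives by $C_\theta$, with the following properties. Put $X=v_*-(0,c_*)$ and $D_*=\partial_t+c_*\partial_y$. For some $\theta_1=C\theta$:*

1. *$\gamma\ge-\theta_1$ and $|X|\le C$.*
2. *The quantities $\nabla^\perp\omega_*-\gamma X$, $D_*\gamma$, $X\cdot\nabla\gamma$, $c_*'$ and $c_*''$ are $o(1)$.*
3. *$\int|\nabla f|^2-\gamma f^2\ge-o(1)\|f\|^2$ for $f\in H_0^1(\Sigma)$.*
4. *$\int(\gamma+2\theta_1)|X|^2f^2\le C\|f\|_{H^1}^2$ for $f\in H^1(\Sigma)$.*

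*Proof.* For $y\ge10L$ take $\gamma=g'(\Psi)$ and $c_*=c$. In the two stages take $\gamma=-p_{xxx}/(p_x-c_*)$, extended by zero off the support of $p_{xxx}$, where
$$
\text{A: }\ p=p_{\alpha_0}+\tau d,\quad c_*=\tau c+\tfrac14(1-\tau);\qquad\quad \text{B: }\ p=Ap_\alpha,\quad c_*=\tfrac14A .
$$
Use the Stage B formula for all $y\le6L$; the factor $A$ cancels in $\gamma$. The limits of these definitions match, and we interpolate as before.

The support of $p_{xxx}$ has two parts. One lies in $[0,x_1]$, where $p_x-c_*\ge\frac1{20}$ (after division by $A$ in Stage B). The other lies near $\alpha$, where $p_x-c_*\le-\frac14$; in Stage A we read $\alpha=\frac23$. On these parts, $-p_{xxx}$ has the sign of the denominator up to $O(\theta)$.

This gives property 1 and $\int|\gamma|\,dx\le C$. It also gives
$$
\int_0^1x(1-x)\gamma_+\,dx\le\frac{\alpha(1-\alpha)}{\hat c+\alpha^2/2}+O(\theta)\le\frac45,
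$$
with $\hat c=\frac19$ in Stage A and $\hat c=\frac14$ in Stage B.

In the stages, every $y$-derivative is $o(1)$. For the exact front, the expressions in property 2 vanish. This proves property 2.

For $f$ supported in $y\le11L$, the form in property 3 is nonnegative by (6). For $f$ supported in $y\ge10L$ it is also nonnegative, because $-\Psi_y$ is a positive solution of $(-\Delta-g'(\Psi))f=0$. A partition $j_1(y)^2+j_2(y)^2=1$ joins the two regions with error $O(L^{-2})\|f\|^2$.

For $y\le10L$, property 4 follows from $\int|\gamma|dx\le C$ and $H^1(0,1)\subset L^\infty$. For the front, $g(\Psi)$ vanishes on $\partial\Sigma$, so integration by parts gives
$$
\int g'(\Psi)|\nabla\Psi|^2f^2=\int g(\Psi)^2f^2-2g(\Psi)f\,\nabla\Psi\cdot\nabla f\le C\|f\|_{H^1}^2 .
$$
Since $g'+2\theta_1\ge0$, the resulting bound restricts to $y\ge10L$. ∎

## 6. Nonlinear stability

Let $(\psi,w)$ be the exact solution of (4)–(5) with the same initial value as $(\psi_*,w_*)$. Hats denote differences, so $\hat w=w-w_*$, and so on.

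**Proposition 8.** *Given $h$, we can choose $\theta$ and then $H$ so that, for all large $L$,*
$$
\|\hat v(t)\|^2+\|\zeta\hat w(t)\|^2\le\kappa^{8/5}\qquad(0\le t\le Y).
$$

*Proof.* The differences satisfy
$$
D\hat\omega+\hat v\cdot\nabla\omega_*+\hat v\cdot\nabla\hat\omega-\kappa\Delta\hat\omega=\operatorname{curl}(K_\perp\hat v+b\hat w)-R_\omega, \tag{8}
$$
$$
D\hat w+\hat v\cdot\nabla\hat w+\sigma\hat w-\kappa\Delta\hat w=-\hat v\cdot(\nabla w_*+b)-R_w. \tag{9}
$$
On $\Sigma$ define
$$
q=\chi^2\hat\omega,\qquad \phi=\mathsf Gq,\qquad \xi=q-\gamma\phi,\qquad m=(\gamma+2\theta_1)^{-1}.
$$
We measure the error by
$$
N^2=\|\hat v\|^2+\|q\|^2+\|\zeta\hat w\|^2+\|\Gamma^2\nabla\hat w\|^2,
$$
$$
Z^2=N^2+\|\hat\omega\|^2+\|\nabla q\|^2+\|\zeta\nabla\hat w\|^2+\|\nabla(\Gamma^2\nabla\hat w)\|^2 .
$$

We have $\|\nabla\hat v\|=\|\hat\omega\|$, $\|\phi\|_{H^2}\lesssim\|q\|$ and $\|\phi\|_{H^1}\lesssim\|\hat v\|$. The function $\hat\psi-\phi$ is harmonic for $L<y<Y-L$ and vanishes at $x=0,1$. By exponential decay in the strip,
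$$
\|\hat\psi-\phi\|_{H^2(2L<y<Y-2L)}=o(1)\|\hat v\|. \tag{10}
$$
By (10) and Lemma 6(2), the right side of (8) has norm at most $o(1)N+C_\theta\kappa\sqrt Y$.

Write $\mathcal R$ for any quantity bounded by
$$
o(1)N^2+C_\theta\big(\kappa\sqrt Y\,N+L^2N^{3/2}Z^{3/2}\big).
$$
We will use the inequalities $\|f\|_4\lesssim\|f\|^{1/2}\|f\|_{H^1}^{1/2}$ and $\|f\|_6\lesssim\|f\|^{1/3}\|f\|_{H^1}^{2/3}$.

**Step 1: the Arnold functional.** Put
$$
Q=\int_\Sigma m\xi^2+|\nabla\phi|^2-\gamma\phi^2 .
$$
By (8), (10) and Lemma 7(2),
$$
D_*q+\operatorname{div}(X\xi)=\mathcal S:=\chi^2(\kappa\Delta\hat\omega-\hat v\cdot\nabla\hat\omega)+\mathcal S_0,
$$
where $\|\mathcal S_0\|\le o(1)N+C_\theta\kappa\sqrt Y$.

Since $Q$ is a quadratic form in $q$, its time derivative equals its value for $\mathcal S=0$ plus $2\int\mathcal S\,(mq+\rho)$. Here
$$
\rho=\phi-m\gamma\phi-\mathsf G(m\gamma\xi+\gamma\phi),\qquad \|\rho\|_{H^2}\le C_\theta N .
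$$

First take $\mathcal S=0$. Up to errors of size $o(1)N$ in $L^2$,
$$
D_*\phi=-\mathsf G\operatorname{div}(X\xi),\qquad D\xi=-\gamma D_*\phi .
$$
Also $Dm=o(1)$. Differentiate the first term of $Q$ along $D$ and the other two along $D_*$. This gives
$$
\dot Q=2\int(1-m\gamma)\,\xi\,D_*\phi+o(1)N^2 .
$$
Now $1-m\gamma=2\theta_1m\le2\sqrt{\theta_1m}$. By Lemma 7(4), for $f\in L^2$,
$$
\Big|\int\xi X\cdot\nabla\mathsf Gf\Big|\lesssim\|\sqrt m\,\xi\|\,\|f\| .
$$
By duality, $\|\mathsf G\operatorname{div}(X\xi)\|\lesssim\|\sqrt m\,\xi\|$. So this part of $\dot Q$ is at most $C\sqrt\theta\,\|\sqrt m\,\xi\|^2+o(1)N^2$. It is essential that this $C$ is absolute.

Next consider the viscous part of $\mathcal S$. We have
$$
\chi^2\Delta\hat\omega=\Delta q-2\operatorname{div}(\hat\omega\nabla\chi^2)+\hat\omega\Delta\chi^2,
$$
and the derivatives of $\chi$ are $o(1)$. Its contribution is therefore at most $-c_\theta\kappa\|\nabla q\|^2+o(1)\kappa\|\hat\omega\|^2+\mathcal R$.

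After integration by parts, the nonlinear contribution is at most $C_\theta$ times
$$
\int|\hat v|\chi^3\hat\omega^2+\|\hat\omega\|\,\|\hat v\|_4\,\|\rho\|_{H^2}.
$$
The integral is at most $\|\hat v\|\,\|q\|_6^{3/2}\|\hat\omega\|^{1/2}$. Both terms are bounded by $C_\theta N^{3/2}Z^{3/2}$. Altogether,
$$
\dot Q+c_\theta\kappa\|\nabla q\|^2\le C\sqrt\theta\,\|\sqrt m\,\xi\|^2+o(1)\kappa\|\hat\omega\|^2+\mathcal R. \tag{11}
$$

**Step 2: the energy.** Multiply (8) by $\hat\psi$ and use (10):
$$
\tfrac12\tfrac d{dt}\|\hat v\|^2+\kappa\|\hat\omega\|^2=\int q\,v_*\cdot\nabla\phi+\mathcal R .
$$
The integrand equals $\xi X\cdot\nabla\phi+\frac12\gamma X\cdot\nabla(\phi^2)-c_*\phi_y\Delta\phi$. By Lemma 7(2), the last two terms integrate to $o(1)N^2$. Hence
$$
\tfrac d{dt}\|\hat v\|^2+2\kappa\|\hat\omega\|^2\le C_\theta\|\sqrt m\,\xi\|\,\|\hat v\|+\mathcal R. \tag{12}
$$

**Step 3: the streamwise velocity.** Multiply (9) by $\zeta^2\hat w$, and use $\sigma\ge0$ and Lemma 6. The nonlinear term is at most $C_\theta L\|\hat v\|\|\zeta\hat w\|_4^2\le C_\theta L^2N^2Z$. Thus
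$$
\tfrac d{dt}\|\zeta\hat w\|^2+\kappa\|\zeta\nabla\hat w\|^2\le C_\theta\|\hat v\|\,\|\zeta\hat w\|+\mathcal R. \tag{13}
$$

**Step 4: its gradient.** Put $P=\int\Gamma^4(\hat w_y^2+\theta\hat w_x^2)$ and differentiate (9). The terms are estimated as follows.

- On $\operatorname{supp}\Gamma$ we have $|\partial_xv_{*,2}|\le C$, and the other entries of $\nabla v_*$ are $o(1)$. So the stretching term is at most $C\theta\int\Gamma^4|\hat w_x\hat w_y|+o(1)N^2\le C\sqrt\theta P+\mathcal R$.
- The terms containing $D\Gamma$ and $\kappa|\nabla\Gamma|^2$ are at most $C_\theta\kappa\|\zeta\nabla\hat w\|^2$, by Lemma 6.
- The source $\hat v\cdot(\nabla w_*+b)$ contributes at most $C_\theta(\|q\|+\|\hat v\|)\sqrt P$, by (10).
- The terms with $\sigma$ and $R_w$ are of type $\mathcal R$.
- The nonlinear terms are bounded by $C_\theta\int(|\hat v|\Gamma^3+|\nabla\hat v|\Gamma^4)|\nabla\hat w|^2$. The first part is handled as in Step 1. The second is at most $C_\theta N\|\Gamma^2\nabla\hat w\|_4^2$, by (10). Both are of type $\mathcal R$.

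Therefore
$$
\dot P+c_\theta\kappa\|\nabla(\Gamma^2\nabla\hat w)\|^2\le C\sqrt\theta P+C_\theta(\|q\|+\|\hat v\|)\sqrt P+C_\theta\kappa\|\zeta\nabla\hat w\|^2+\mathcal R. \tag{14}
$$

**Step 5: closing the estimate.** Put
$$
\mathcal E=Q+\beta_1\|\hat v\|^2+\beta_2\|\zeta\hat w\|^2+\beta_3P,
$$
where $1\gg\beta_1\gg\beta_2\gg\beta_3>0$ depend only on $\theta$. By Lemma 7(3),
$$
\mathcal E\ge\|\sqrt m\,\xi\|^2+\tfrac12\beta_1\|\hat v\|^2+\beta_2\|\zeta\hat w\|^2+\beta_3P\ge c_\theta N^2 .
$$
Add (11)–(14) with these weights. The cross terms are at most
$$
C_\theta\big(\sqrt{\beta_1}+\sqrt{\beta_2/\beta_1}+\sqrt{\beta_3/\beta_1}\big)\mathcal E\le\sqrt\theta\,\mathcal E .
$$
The viscous terms on the right of (11) and (14) are absorbed by the dissipation in (12) and (13). Thus
$$
\dot{\mathcal E}+c_\theta\kappa Z^2\le C\sqrt\theta\,\mathcal E+\mathcal R .
$$

As long as $N\le\kappa^{4/5}$, Young's inequality gives
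$$
C_\theta L^2N^{3/2}Z^{3/2}\le c_\theta\kappa Z^2+C_\theta L^8\kappa^{-3}N^6\le c_\theta\kappa Z^2+o(1)N^2 .
$$
For $H$ and then $L$ large, we conclude that
$$
\dot{\mathcal E}\le C_1\sqrt\theta\,\mathcal E+C_\theta\kappa^2Y,\qquad \mathcal E(0)=0,
$$
with $C_1$ absolute.

Choose $\theta$ so that $C_1\sqrt\theta\le h/400$. Then $e^{C_1\sqrt\theta Y}\le e^{L/10}=\kappa^{-1/5}$. Hence $N^2\le C_\theta Y^2\kappa^{9/5}$, which is less than $\frac12\kappa^{8/5}$ for large $L$. By continuity, $N\le\kappa^{4/5}$ on all of $[0,Y]$. ∎

## 7. Proof of Theorem 1

Given $h$, fix $\theta$ and $H$ as in Proposition 8. Given a small $\nu$, let $Y$ be an even integer nearest to $60|\log\nu|/h$. Put $\kappa=WY\nu$ and $L=2|\log\kappa|$. As $\nu\to0$ we have $L\to\infty$ and $Y/L\to30/h$, so Proposition 8 applies.

The stream function $\psi_*$ is exponentially close to $\bar p$ for $10L\le y\le14L+ct$. Hence
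$$
\|v(t)\|^2\gtrsim L+t .
$$
On $\{x\le\frac1{10},\ 4L\le y\le6L\}$ we have $\zeta=1$, $w_*\gtrsim1$ and $K\gtrsim\tau\tau'I$. Since $\int_{\mathbb R}\tau\tau'=\frac12$, Proposition 8 gives
$$
\int(v,w)\cdot K(v,w)\gtrsim1 .
$$

Extend the solution by reflection in $x$, and rescale:
$$
U(t,\mathbf x)=W^{-1}(v,w)(Yt/W,\,Yx,\,Yy).
$$
This solves (2) in $\Omega_0$ with viscosity $\nu$. Its friction matrix $YW^{-1}K(Yx,Yy)$ is admissible and compactly supported in $\{0<y<h\}$. The datum $U(0)$ is smooth, compactly supported and bounded by an absolute constant. It equals $e$ for $17L/Y\le y\le1-L/Y$, which is a neighbourhood of $[h,1-h]$.

Because $W$ is absolute, the two lower bounds become
$$
\|U(t)-e\|^2\gtrsim t,\qquad \mathcal D(t)\gtrsim1\qquad(0\le t\le1),
$$
with absolute constants. The first bound comes from the two components orthogonal to $e$.

Apply Proposition 2 with $\delta\ll h$. This gives (a), (b) and the first two inequalities in (c). Finally, the energy inequality gives $\|u(t)\|^2\le1+Ch-2c_0t$, and so
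$$
\int_\Omega u(t)\cdot e\le\tfrac12\big(|\Omega|+\|u(t)\|^2\big)\le1-c_0t+C_0h .\qquad∎
$$
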